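\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Qb}{\mathbf{Q}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\SL}{\mathrm{SL}}
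\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Confdim}{\operatorname{Confdim}}

\begin{document}

\title{Singularity of harmonic measures for Anosov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely supported random walk on a Zariski dense Anosov subgroup of $\SL(d,\R)$ has harmonic measure singular to every Patterson--Sullivan measure, provided that the group is cubulated or that its boundary has conformal dimension less than $d$. We give corresponding results in all semisimple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the identity component of the group of real points of a semisimple algebraic group, and let $\G$ be a Zariski dense discrete subgroup. The main example is $G=\SL(d,\R)$ with $d\ge3$. A random walk on $\G$ converges to a point of the limit set, and the law of this point is the \emph{harmonic measure}. The limit set also carries the Patterson--Sullivan measures, which come from the geometry of $G$. The singularity problem asks whether a walk with finitely many possible steps can produce one of these geometric measure classes.

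To state it precisely, let $\kappa:G\to\af$ be the Cartan projection and $\theta$ a non-empty set of simple restricted roots. A finitely generated $\G$, with word norm $|\cdot|$, is \emph{$\theta$-Anosov} if $\alpha(\kappa(x))\ge c|x|-C$ for all $x\in\G$ and $\alpha\in\theta$, with constants $c,C>0$. Such a group is word hyperbolic, and its limit set in the flag variety of type $\theta$ is a copy of the Gromov boundary $\partial\G$. Let $\psi$ be a real linear combination of the fundamental weights attached to $\theta$. We call $\psi$ \emph{critical} if $\psi(\kappa(x))\ge c|x|-C$ for some $c,C>0$ and the series $\sum_{x\in\G}e^{-t\psi(\kappa(x))}$ has abscissa of convergence $t=1$. Each critical $\psi$ has a Patterson--Sullivan measure $m_\psi$ on $\partial\G$ \cite{Quint,Sambarino,CZZ}. When $\#\theta\ge2$ there is a continuum of them.

Let $\mu$ be a finitely supported probability measure whose support generates $\G$ as a group. Write $\{w_n\}$ for the $\mu$-random walk, $\nu$ for its harmonic measure, $h(\mu)$ for its asymptotic entropy, and
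\[
l_\psi(\mu):=\lim_{n\to\infty}\frac1n\psi(\kappa(w_n)).
\]
The fundamental inequality of Guivarc'h reads $h(\mu)\le l_\psi(\mu)$.

\begin{definition}
The pair $(\G,\psi)$ has the \emph{singularity property} if, for every such $\mu$, we have $h(\mu)<l_\psi(\mu)$ and the measures $\nu$ and $m_\psi$ are mutually singular.
\end{definition}

Kaimanovich and Le Prince \cite{KLP} conjectured singularity with respect to Lebesgue measure. For cocompact Fuchsian groups this was proved recently by B\'enard \cite{Benard} and by Kosenko and Tiozzo \cite{KT}. Bogachev \cite{Bogachev} treated a class of real hyperbolic lattices which, thanks to the surface subgroups of Kahn and Markovic, contains all cocompact Kleinian groups. These are results in rank one. Kim and Zimmer \cite{KZ} studied the singularity conjecture for Patterson--Sullivan measures, also in higher rank. Their method turns non-singularity into a comparison between the Green metric and $\psi\circ\kappa$. For Anosov groups this gives no contradiction by itself, since both quantities are comparable to the word norm. As far as we know, the problem has remained open for Anosov groups in higher rank, even for Zariski dense surface groups in $\SL(3,\R)$. We solve it under either of two conditions on the abstract group $\G$.

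A subgroup $H$ of $\G$ has \emph{codimension one} if the Schreier graph of $H\backslash\G$ has more than one end. An infinite hyperbolic group has a quasiconvex subgroup of this kind if it is cubulated, or if it splits over a quasiconvex subgroup. Examples are free groups, surface groups, closed hyperbolic $3$-manifold groups and hyperbolic Coxeter groups (see \cite{Sageev,BW}).

\begin{theorem}\label{Thm:1}
Let $\G$ be a Zariski dense $\theta$-Anosov subgroup of $G$ with a quasiconvex subgroup of codimension one, and let $\psi$ be critical. Then $(\G,\psi)$ has the singularity property in each of the following cases:
\begin{enumerate}
\item every root in $\theta$ has multiplicity one, as is always the case when $G$ is split, for example $G=\SL(d,\R)$;
\item $\psi$ is not a rational combination of fundamental weights.
\end{enumerate}
\end{theorem}

The second theorem requires no subgroup and no condition on $\psi$. Let $\Confdim(\partial\G)$ be the Ahlfors regular conformal dimension. Let $h^\vee(G)$ be the smallest dual Coxeter number of a simple ideal of the complexified Lie algebra of $G$. Thus $h^\vee(\SL(d,\R))=d$, and $h^\vee(G)\ge2$ for all $G$.

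\begin{theorem}\label{Thm:2}
Let $\G$ be a Zariski dense $\theta$-Anosov subgroup of $G$ such that
\[
\Confdim(\partial\G)<h^\vee(G).
\]
Then $(\G,\psi)$ has the singularity property for every critical $\psi$.
\end{theorem}

\begin{corollary}\label{Cor}
\begin{enumerate}
\item The singularity property holds, for all critical $\psi$, for Zariski dense Anosov surface groups in every $G$, for all Zariski dense Anosov subgroups of $\SL(3,\R)$, and for all Zariski dense projective Anosov subgroups of $\SL(4,\R)$.
\item Suppose that a finitely supported $\mu$ generates a Zariski dense Hitchin subgroup of $\SL(d,\R)$, and has Lyapunov exponents $\lambda_1>\dots>\lambda_d$. Then $h(\mu)<\lambda_i-\lambda_{i+1}$ for every $i$. The stationary measure on $\mathbb P(\R^d)$ has Hausdorff dimension less than $1$, so it is singular to arc length on the limit curve.
\end{enumerate}
\end{corollary}

We do not assume that $\mu$ is symmetric, or that it generates $\G$ as a semigroup. On the other hand, we do not settle the problem for all Anosov groups. Neither theorem applies to cocompact lattices in $\mathrm{Sp}(n,1)$, $n\ge2$, for example. We know of no Zariski dense Anosov subgroup of a split group that is not covered by Theorem \ref{Thm:1}.

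Our first step uses a principle by which Tanaka \cite{Tanaka} also separates measures on a product of boundaries: dimension is entropy over drift, so two measures can fail to be singular only if an equality of entropies holds. Here that equality is $h(\mu)=l_\psi(\mu)$. It is unchanged by time reversal, and so it controls both ends of a bilateral path. It forces the harmonic current on $\partial\G\times\partial\G$ to be a multiple of the Bowen--Margulis--Sullivan current (Theorem \ref{Thm:dim}). For hyperbolic metrics, statements of this kind go back to \cite{LePrince,BHM,GMM}, and the harmonic current appears in \cite{Kai94}.

It remains to tell the two currents apart. The Taylor coefficients of the density of the second one form an infinite dimensional highest weight module. The first one factors through every set that the paths have to cross. For Theorem \ref{Thm:1} this set is a neighborhood of a subgroup. Cutting along a subgroup is in the line of \cite{Benard,KT,Bogachev}, and we claim no novelty for that step. The additional difficulty in higher rank is that the module can be degenerate and the limit set is fractal. For Theorem \ref{Thm:2} we use many thin cuts at once, and show that the Gelfand--Kirillov dimension of the module is at most $p-1$ for all $p\ge1$ larger than $\Confdim(\partial\G)$. This count is modeled on the bounds of Colding and Minicozzi for harmonic functions of polynomial growth \cite{CM}. It uses the spectral gap to discard long detours, as in proofs of Ancona's inequality \cite{Gouezel}.

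Section \ref{Sec:prelim} collects known facts. Section \ref{Sec:dim} treats the equality case of the fundamental inequality. Section \ref{Sec:kernel} studies the Patterson--Sullivan kernel, and Section \ref{Sec:rank} bounds the rank of the harmonic current. The theorems are deduced in Section \ref{Sec:proofs}.

\subsection*{Notations}
The identity of $\G$ is $o$, and $\overline\G:=\G\cup\partial\G$. The Gromov product based at $x$ is $(\cdot|\cdot)_x$, and we omit the base point when it is $o$. The set of pairs of distinct boundary points is $\partial^2\G$. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Preliminary}\label{Sec:prelim}

From now on $\G$ is Zariski dense and $\theta$-Anosov, $\psi$ is critical, and $\mu$ is as in the introduction. We abbreviate $h=h(\mu)$, $l=l_\psi(\mu)$ and $\psi(x)=\psi(\kappa(x))$.

\subsection{Random walks on word hyperbolic groups}
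Let $w_n=x_1\cdots x_n$, with independent increments of law $\mu$, and let $\mu_n$ be the law of $w_n$. We write $\Pb_x$ for the law of the walk started at $x$. Define shadows by
\[
\Oc(x,R):=\{\eta\in\partial\G:(x|\eta)\ge|x|-R\}.
\]
The following facts are in \cite[Section 7]{Kai00} and \cite{KV}. Almost surely $w_n$ converges to a point $w_\infty\in\partial\G$, whose law $\nu$ has no atoms, and $|w_n|/n$ has a positive limit. In particular $l>0$. For every $\varepsilon>0$, almost surely
\begin{equation}\label{Eq:Shannon}
\mu_n(w_n)\ge e^{-n(h+\varepsilon)}\quad\text{and}\quad w_\infty\in\Oc(w_n,\varepsilon n)\quad\text{for all large $n$}.
\end{equation}
The space $(\partial\G,\nu)$ is the Poisson boundary, so that
\begin{equation}\label{Eq:Furstenberg}
h=\Eb\log\frac{d(x_1\nu)}{d\nu}(w_\infty).
\end{equation}
By \cite[Section 5]{BQ1},
\begin{equation}\label{Eq:log}
\sup_{x\in\G}\int(x|\eta)\,d\nu(\eta)<\infty.
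\end{equation}
Since $\G$ is non-amenable, the operator $\mathsf P(x,y)=\mu(x^{-1}y)$ on $\ell^2(\G)$ satisfies \cite{DG}
\begin{equation}\label{Eq:gap}
\|\mathsf P^n\|\le C\varrho^n\quad\text{for some $\varrho<1$}.
\end{equation}
Zariski density implies that $\nu$, viewed on a flag variety, gives no mass to proper algebraic subvarieties. This is Furstenberg's lemma on proper subspaces \cite[Chapter 4]{BQ2}, applied to irreducible representations of $G$. All these statements also hold for $\check\mu(x):=\mu(x^{-1})$, whose harmonic measure we denote by $\check\nu$.

\subsection{Anosov groups}
We refer to \cite{GGKW,BPS} for this material. Let $\gf=\mf\oplus\af\oplus\bigoplus_\beta\gf_\beta$ be the restricted root decomposition. Let $\nf^+$ be the sum of the $\gf_\beta$ over the positive roots $\beta$ that involve an element of $\theta$, let $\nf^-$ be its opposite, and let $P^\pm$ be the parabolic subgroups with these nilradicals. There are continuous equivariant embeddings of $\partial\G$ in $G/P^+$ and in $G/P^-$, which send distinct points to transverse flags and attracting fixed points to attracting fixed points.

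For each $\alpha\in\theta$ there is an irreducible representation $V_\alpha$ whose highest restricted weight $\chi_\alpha$ is a positive integer multiple of the fundamental weight of $\alpha$, and whose highest weight space is a $P^+$-invariant line $\R v_\alpha$. Let $v^*_\alpha$ span the $P^-$-invariant line of $V_\alpha^*$, with $\langle v_\alpha^*,v_\alpha\rangle=1$. Choose a Euclidean norm with $\log\|g\|_{V_\alpha}=\chi_\alpha(\kappa(g))$. A point $\eta\in\partial\G$ determines, up to sign, unit vectors $v_\alpha(\eta)\in V_\alpha$ and $v_\alpha^*(\eta)\in V_\alpha^*$, and $\langle v^*_\alpha(\xi),v_\alpha(\eta)\rangle\ne0$ for $\xi\neq\eta$. If $x\to\eta$ and $x^{-1}\to\xi$, then on $V_\alpha$
\begin{equation}\label{Eq:Cartan}
x/\|x\|\to\pm\, v_\alpha(\eta)\otimes v_\alpha^*(\xi).
\end{equation}

Write $\psi=\sum_{\alpha\in\theta}s_\alpha\chi_\alpha$. Some of the $s_\alpha$ may be negative, but at least one is positive. Put
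\[
\sigma(x,\eta):=\sum_\alpha s_\alpha\log\|xv_\alpha(\eta)\|,\qquad
\check\sigma(x,\xi):=\sum_\alpha s_\alpha\log\|xv^*_\alpha(\xi)\|.
\]
These are continuous cocycles. By \cite{Sambarino,CZZ}, there are unique probability measures $m=m_\psi$ and $\check m$ on $\partial\G$ such that
\begin{equation}\label{Eq:PS}
m(xA)=\int_Ae^{-\sigma(x,\cdot)}\,dm,\qquad \check m(xA)=\int_Ae^{-\check\sigma(x,\cdot)}\,d\check m
\end{equation}
for all $x\in\G$ and all Borel sets $A$. They have full support and no atoms. Moreover, the \emph{Bowen--Margulis--Sullivan current}
\[
d\Mc(\xi,\eta):=\prod_{\alpha\in\theta}\big|\langle v_\alpha^*(\xi),v_\alpha(\eta)\rangle\big|^{-s_\alpha}\,d\check m(\xi)\,dm(\eta)
\]
is a $\G$-invariant and ergodic Radon measure on $\partial^2\G$.

The next lemma is standard. It also holds for $\check\sigma$ and $\check m$, with $\psi(x^{-1})$ in place of $\psi(x)$.

\begin{lemma}\label{Lem:shadow}
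\begin{enumerate}
\item $|\sigma(x,\eta)-\psi(x)|\le C(1+(x^{-1}|\eta))$ for all $x$ and $\eta$.
\item $m(\Oc(x,R))\le Ce^{CR-\psi(x)}$ for all $x$ and $R\ge 0$. There is $R_0$ such that $m(\Oc(x,R_0))\ge ce^{-\psi(x)}$ for all $x$.
\item For every $R$ there is $N$ with the following property. For every geodesic ray or line ending at $\eta$ and every $r\in\R$, at most $N$ points $x$ within distance $R$ of the geodesic satisfy $|\sigma(x^{-1},\eta)-r|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $(x^{-1}|\eta)$ is bounded, then \eqref{Eq:Cartan}, transversality and compactness give $\|xv_\alpha(\eta)\|\ge c\|x\|$. In general write $x=x'x''$, where $(x'')^{-1}$ lies on a geodesic from $o$ to $x^{-1}$ at distance $\lfloor(x^{-1}|\eta)\rfloor$ from $o$. Then $((x')^{-1}|x''\eta)$ is bounded, and hence
\begin{equation}\label{Eq:norm}
\|x\|\ge\|xv_\alpha(\eta)\|\ge ce^{-C(x^{-1}|\eta)}\|x\|.
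\end{equation}
This gives (1).

(2) Up to changing $R$ by a bounded amount, $x^{-1}\Oc(x,R)$ is the set $\{\eta:(x^{-1}|\eta)\le R\}$. For large $R$ its measure is at least $1/2$, since $m$ has no atoms. Now apply (1) and \eqref{Eq:PS}.

(3) Let $x,y$ be two such points, with $y$ further along the geodesic. Then $(x|\eta)_y$ is bounded in terms of $R$. By (1),
\[
\sigma(x^{-1},\eta)-\sigma(y^{-1},\eta)=\sigma(x^{-1}y,y^{-1}\eta)\ge\psi(x^{-1}y)-C_R.
\]
Since $\psi$ is critical, $|x^{-1}y|$ is bounded in terms of $R$.
\end{proof}

\section{Entropy and the product of boundaries}\label{Sec:dim}

Let $\Qb_x$ be the law of a bilateral path $\{w_n\}_{n\in\Z}$ with $w_0=x$ whose future and past are independent $\mu$- and $\check\mu$-random walks. Its pair of endpoints lies in $\partial^2\G$ and has law $x\check\nu\times x\nu$. The measure $\Qb:=\sum_x\Qb_x$ gives the cylinder $\{w_a=y_a,\dots,w_b=y_b\}$ the mass $\prod_i\mu(y_i^{-1}y_{i+1})$. It is therefore invariant under $\G$ and under the time shift. The shift has a Borel fundamental domain, for instance the set of paths on which $|w_n|$ first attains its minimum at $n=0$.

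The \emph{harmonic current} $\Jc$ is the image, under the endpoint map, of $\Qb$ restricted to a fundamental domain. It does not depend on the choice of the domain. Hence it is a non-zero $\G$-invariant measure on $\partial^2\G$.

Let $D\subset\G$. Placing the origin of time at the first, or at the last, visit to $D$ gives
\begin{equation}\label{Eq:cut}
\Jc\ge\sum_{x\in D}\check\nu^D_x\times x\nu,\qquad\Jc\ge\sum_{x\in D}x\check\nu\times\nu^D_x.
\end{equation}
Here $\nu_x^D(A):=\Pb_x(w_\infty\in A,\ w_n\notin D\text{ for all }n\ge1)$, and $\check\nu_x^D$ is defined in the same way from $\check\mu$. The first (respectively second) inequality is an equality on a set $B\subset\partial^2\G$ whenever almost every path with endpoints in $B$ has a first (respectively last) visit to $D$.

\begin{theorem}\label{Thm:dim}
If $h<l$, then $\nu$ and $m$ are mutually singular. If $h\ge l$, then
\[
\Jc=c\Mc,\qquad\nu\le Cm,\qquad\check\nu\le C\check m
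\]
for some finite positive constants $c$ and $C$.
\end{theorem}

The first assertion is the upper bound in the formula for dimension as entropy over drift (cf.\ \cite{LePrince} and \cite[Section 3]{Tanaka}).

\begin{lemma}\label{Lem:singular}
If $h<l$, then $\nu$ and $m$ are mutually singular.
\end{lemma}

\begin{proof}
Let $A_n:=\{x:\mu_n(x)\ge e^{-n(h+\varepsilon)},\ \psi(x)\ge n(l-\varepsilon)\}$, so that $\#A_n\le e^{n(h+\varepsilon)}$. By \eqref{Eq:Shannon}, $\nu$ is carried by
\begin{equation}\label{Eq:cover}
\limsup_{n\to\infty}\bigcup_{x\in A_n}\Oc(x,\varepsilon n).
\end{equation}
By Lemma \ref{Lem:shadow}(2), the $n$-th union has $m$-measure at most $Ce^{n(h-l+C\varepsilon)}$. This is summable for small $\varepsilon$, and then the set \eqref{Eq:cover} is $m$-null.
\end{proof}

\begin{lemma}\label{Lem:ac}
If $h\ge l$, then $\nu\ll m$ and $\check\nu\ll\check m$.
\end{lemma}

\begin{proof}
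For $r>0$ let $\tau$ be the first time at which $\psi(w_n)\ge r$, and let $\mu_\tau$ be the law of $w_\tau$. The set $\{\psi<r\}$ is finite, so $\mu_\tau$ has finite support and $\Eb\tau<\infty$ by \eqref{Eq:gap}. Put $\eta_n:=w_n^{-1}w_\infty$. We have
\[
\sigma(w_\tau,\eta_\tau)=\sum_{n=1}^\tau\sigma(x_n,\eta_n),\qquad
\log\frac{d(w_\tau\nu)}{d\nu}(w_\infty)=\sum_{n=1}^\tau\log\frac{d(x_n\nu)}{d\nu}(\eta_{n-1}).
\]
In each sum the terms are integrable and identically distributed. The $n$-th term depends only on $x_n,x_{n+1},\dots$, so it is independent of $\{\tau\ge n\}$, and Wald's identity applies.

The point $\eta_\tau$ has law $\nu$ and is independent of $w_\tau$. By Lemma \ref{Lem:shadow}(1) and \eqref{Eq:log}, we have $\Eb|\sigma(w_\tau,\eta_\tau)-\psi(w_\tau)|\le C$. The same bound at deterministic times shows that $\Eb\sigma(x_1,\eta_1)=l$. Also $\mu_\tau*\nu=\nu$, which gives $d(x\nu)/d\nu\le1/\mu_\tau(x)$. Together with \eqref{Eq:Furstenberg}, these facts yield
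\begin{equation}\label{Eq:Wald}
\Eb\psi(w_\tau)\le l\,\Eb\tau+C,\qquad-\Eb\log\mu_\tau(w_\tau)\ge h\,\Eb\tau,
\end{equation}
with $C$ independent of $r$.

Consider the probability density with respect to $m$ given by
\[
f_r:=\sum_x\mu_\tau(x)\frac{\mathbf 1_{\Oc(x,R_0)}}{m(\Oc(x,R_0))}.
\]
If $\mu_\tau(x)>0$ and $\eta\in\Oc(x,R_0)$, then $\sigma(x^{-1},\eta)=-\sigma(x,x^{-1}\eta)$ is within a bounded distance of $-r$. By Lemma \ref{Lem:shadow}(3), at most $N$ terms of the sum are non-zero at any point, with $N$ independent of $r$. Convexity of $t\log t$, Lemma \ref{Lem:shadow}(2) and \eqref{Eq:Wald} give
\[
\int f_r\log f_r\,dm\le\log N+\sum_x\mu_\tau(x)\log\frac{\mu_\tau(x)}{m(\Oc(x,R_0))}\le C+(l-h)\Eb\tau\le C.
\]
Thus the $f_r$ are uniformly integrable. As $r\to\infty$ the shadow of $w_\tau$ shrinks to $w_\infty$, so $f_rm\to\nu$ weakly. It follows that $\nu\ll m$.

The $\check\mu$-random walk at time $n$ has the law of $w_n^{-1}$. Hence its entropy is $h$, and its drift for the function $x\mapsto\psi(x^{-1})$ is $l$. The same argument gives $\check\nu\ll\check m$.
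\end{proof}

\begin{lemma}\label{Lem:Radon}
The measure $\Jc$ is finite on compact subsets of $\partial^2\G$.
\end{lemma}

\begin{proof}
Along almost every path from $\xi$ to $\eta$, the sequence $\sigma(w_n^{-1},\eta)$ has increments bounded by a constant $R$. It tends to $+\infty$ as $n\to-\infty$ by Lemma \ref{Lem:shadow}(1), and to $-\infty$ as $n\to+\infty$ because $l>0$. So it visits $[-R,R]$. For compact $B$ we obtain
\[
\Jc(B)\le\int\#\{x:(x\xi,x\eta)\in B,\ |\sigma(x,\eta)|\le R\}\,d\check\nu(\xi)\,d\nu(\eta).
\]
If $(x\xi,x\eta)\in B$, then $x^{-1}$ lies within a bounded distance of a geodesic from $\xi$ to $\eta$. The integrand is therefore bounded, by Lemma \ref{Lem:shadow}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:dim}]
By Lemma \ref{Lem:singular} we may assume $h\ge l$. Since $\Jc\le\sum_xx\check\nu\times x\nu$, Lemma \ref{Lem:ac} gives $\Jc\ll\Mc$. The density is $\G$-invariant, so it is constant by ergodicity. The constant is finite by Lemma \ref{Lem:Radon}.

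Apply \eqref{Eq:cut} with $D=\{o\}$. The measure $\nu_o^D$ is non-zero by transience, and it has no atoms. Choose disjoint compact sets $U_1,U_2$ of positive $\nu_o^D$-measure, and cover $\partial\G$ by compact sets $V_1,V_2$ with $V_i\cap U_i=\emptyset$. For Borel $A\subset V_i$,
\[
\check\nu(A)\,\nu_o^D(U_i)\le c\Mc(A\times U_i)\le C\check m(A).
\]
This proves $\check\nu\le C\check m$. The bound for $\nu$ is symmetric.
\end{proof}

\section{The Patterson--Sullivan kernel}\label{Sec:kernel}

An element of $G$ is \emph{loxodromic} if it is conjugate to $b\exp a$, where $a$ lies in the open positive Weyl chamber and $b$ lies in the centralizer of $\af$ in the maximal compact subgroup. The pairs $(\gamma^-,\gamma^+)$ of repelling and attracting fixed points of loxodromic elements $\gamma\in\G$ are dense in $\partial^2\G$ \cite[Section 3.6]{Benoist}. Fix one such $\gamma$. Conjugating $\G$ changes neither $l$ nor the classes of $m$ and $\check m$, so we may assume that $\gamma=b\exp a$.

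By transversality, a point $\eta\ne\gamma^-$ has image $\exp(y)P^+$ in $G/P^+$ for a unique $y=y(\eta)\in\nf^-$. Likewise a point $\xi\ne\gamma^+$ has image $\exp(-z)P^-$ in $G/P^-$ for a unique $z=z(\xi)\in\nf^+$. We have $y(\gamma^+)=0$, $z(\gamma^-)=0$, and $\gamma$ acts by $\Ad_\gamma$ in both coordinates. Define
\[
F(g):=\prod_{\alpha\in\theta}|\langle v_\alpha^*,gv_\alpha\rangle|^{-s_\alpha},\qquad K(z,y):=F(\exp z\exp y).
\]
Put $dm_0:=\prod_\alpha\|\exp(y)v_\alpha\|^{s_\alpha}dm$ and $d\check m_0:=\prod_\alpha\|\exp(-z)v^*_\alpha\|^{s_\alpha}d\check m$. The definitions and \eqref{Eq:PS} give
\begin{equation}\label{Eq:coord}
d\Mc=K(z,y)\,d\check m_0\,dm_0,\qquad m_0(\gamma A)=e^{-\psi(a)}m_0(A).
\end{equation}

Give the linear coordinates on $\gf_{\beta}$ and $\gf_{-\beta}$ the \emph{weight} $\beta(a)>0$, for each positive root $\beta$, and extend the weight additively to monomials. Only finitely many monomials have weight below a given bound.

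\begin{lemma}\label{Lem:unique}
A germ of a real analytic function at $0\in\nf^-$ which vanishes at $y(\eta)$ for all $\eta$ near $\gamma^+$ is zero. The same holds for $\nf^+$ and $\gamma^-$.
\end{lemma}

\begin{proof}
Suppose that the germ $f$ is not zero. Let the polynomial $f_q$ be the part of its Taylor series of lowest weight $q$. Choose integers $t\to\infty$ along which $b^t$ tends to the identity. For every $\eta\ne\gamma^-$,
\[
f_q(y(\eta))=\lim e^{qt}f(y(\gamma^t\eta))=0.
\]
But the limit set is $\G$-invariant, hence Zariski dense in $G/P^+$. So $f_q=0$, a contradiction. For the second statement use $\gamma^{-1}$.
\end{proof}

Each $\langle v_\alpha^*,\exp z\exp y\,v_\alpha\rangle$ is a polynomial which equals $1$ at $y=0$. Therefore $K$ is analytic in $y$ near $0$, uniformly for $z$ in compact sets, and its Taylor coefficients in $y$ are polynomials in $z$. Let $\Lc$ be their linear span. Write $K=\sum_qK_q$, where $K_q$ has weight $q$ in $y$. Since $F$ is invariant under conjugation by $\exp(\R a)$, the polynomial $K_q$ also has weight $q$ in $z$. Let $\Lc_q$ be the span of the polynomials $K_q(\cdot,y)$, and put
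\[
n(W):=\sum_{q\le W}\dim\Lc_q.
\]

We identify $\Lc$ with a highest weight module. The enveloping algebra $\mathcal U(\gf_\C)$ acts by right differentiation on analytic germs at the identity of $G$. The Lie algebra of $P^+$ acts on $F$ by a character, which equals $-\psi$ on $\af$ and vanishes on $\mf$ and on the positive root spaces. So
\[
L:=\mathcal U(\gf_\C)F=\mathcal U(\nf^-_\C)F
\]
is a module of highest weight $-\psi$. All elements of $L$ transform by one and the same character under left translation by $P^-$. Since $P^-\exp(\nf^+)$ is a neighborhood of the identity, they are determined by their restrictions to $\exp(\nf^+)$. By the Poincar\'e--Birkhoff--Witt theorem, restriction identifies $L$ with $\Lc\otimes\C$. It sends derivatives of $F$ of order at most $j$ into the span of the Taylor coefficients of order at most $j$.

\begin{lemma}\label{Lem:GK}
We have $n(W)\ge cW^{h^\vee(G)-1}$ for all large $W$.
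\end{lemma}

\begin{proof}
Some $s_\alpha$ is positive, so $-\psi$ is not dominant, and the simple quotient of $L$ is infinite dimensional. The Gelfand--Kirillov dimension of an infinite dimensional simple highest weight module is half the dimension of a non-zero nilpotent orbit \cite[Chapters 10 and 17]{Jantzen}. In a simple Lie algebra the smallest such orbit has dimension $2h^\vee-2$ \cite{Wang}. The dimension of the span of the derivatives of $F$ of order at most $j$ is, for large $j$, a polynomial in $j$ whose degree is the Gelfand--Kirillov dimension of $L$. This degree is thus at least $h^\vee(G)-1$. Monomials of degree at most $j$ have weight at most $Cj$, and the lemma follows.
\end{proof}

The space $\Lc$ may be much smaller than the space of all polynomials. This happens, for example, when $\psi$ is a simple root of $\SL(d,\R)$ with $d\ge3$. However, it still contains a non-trivial algebra.

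\begin{lemma}\label{Lem:algebra}
In either case of Theorem \ref{Thm:1}, there is a non-zero linear form $\pi:\nf^+\to\R$ such that $\pi^j\in\Lc$ for all $j\ge0$.
\end{lemma}

\begin{proof}
Choose $\alpha\in\theta$ with $s_\alpha>0$ in case (1), and with $s_\alpha$ irrational in case (2). Let $\nf_\alpha^\pm:=\gf_{\pm\alpha}\oplus\gf_{\pm2\alpha}$, and consider the reductive algebra $\mathfrak l:=\nf_\alpha^-\oplus\mf\oplus\af\oplus\nf_\alpha^+$. The module $\mathcal U(\mathfrak l_\C)F$ is a non-zero quotient of the generalized Verma module induced from the character $-\psi$ of $\mf\oplus\af\oplus\nf_\alpha^+$.

We claim that this Verma module is simple. In case (1) we have $\gf_{2\alpha}=0$, the spaces $\gf_{\pm\alpha}$ generate $\mathfrak{sl}_2(\R)$, and a Verma module of $\mathfrak{sl}_2$ with negative highest weight is simple. In case (2) we use the criterion \cite[Theorem 9.12]{Humphreys}: the module is simple if $\langle-\psi+\rho,\beta^\vee\rangle$ is not a positive integer for any absolute root $\beta$ of $(\nf_\alpha^+)_\C$, where $\rho$ is half the sum of the positive roots of $\mathfrak l_\C$. For such $\beta$, the integer $\langle\chi_{\alpha'},\beta^\vee\rangle$ is zero if $\alpha'\ne\alpha$ and positive if $\alpha'=\alpha$. So $\langle\psi,\beta^\vee\rangle$ is irrational, and the criterion applies.

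Consequently $u\mapsto uF$ is injective on $\mathcal U((\nf_\alpha^-)_\C)$. Let $\nf'$ be the ideal of $\nf^+$ spanned by its root spaces other than $\gf_\alpha$ and $\gf_{2\alpha}$. Conjugation by $\exp(\nf_\alpha^-)$ sends $\exp(\nf')$ into the subgroup generated by the positive root spaces, under which $F$ is right invariant. Hence each $uF$ is right invariant under $\exp(\nf')$, and the corresponding polynomial depends only on the $\nf_\alpha^+$-component of $z$.

We have obtained a weight preserving injection of $\mathcal U((\nf_\alpha^-)_\C)$ into the complex polynomials on $\nf_\alpha^+$. The two spaces have the same finite dimension in each weight, so the injection is onto. Any non-zero linear form in the $\gf_\alpha$-component of $z$ can be taken as $\pi$.
\end{proof}

\section{The rank of the harmonic current}\label{Sec:rank}

Let $S:=\supp\mu$. For a function $\Phi$ on $\G$ put
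\[
|\nabla\Phi|(x):=\max\{|\Phi(xs)-\Phi(x)|:s\in S\cup S^{-1}\},\qquad E_p(\Phi):=\sum_{x\in\G}|\nabla\Phi|(x)^p.
\]
We keep the loxodromic element $\gamma$ of Section \ref{Sec:kernel}.

\begin{proposition}\label{Prop:rank}
Suppose that $h\ge l$. Let $p\ge1$, and suppose that there is a continuous function $f:\overline\G\to\R$ with $E_p(f)<\infty$ and $f(\gamma^-)\ne f(\gamma^+)$. Then $n(W)\le CW^{p-1}$ for all $W\ge1$.
\end{proposition}

We first estimate hitting operators. Let $t,k$ be positive integers, and let $\Phi:\G\to[0,t]$ satisfy $E_p(\Phi)<\infty$. For $1\le i\le kt$ put
\[
D_i:=\{x\in\G:\Phi(x)\ge i/k\},\qquad\Sigma_i:=D_i\cap(\G\setminus D_i)S.
\]
Let $\tau_i\ge0$ be the first time at which the walk is in $D_i$. If the walk starts in $\Sigma_{i-1}$ and $\tau_i<\infty$, then $w_{\tau_i}\in\Sigma_i$. This is also true when $\tau_i=0$, because $D_i\subset D_{i-1}$. For $i\ge2$ define $T_i:\ell^2(\Sigma_i)\to\ell^2(\Sigma_{i-1})$ by the matrix
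\[
T_i(x,x'):=\Pb_x(\tau_i<\infty,\ w_{\tau_i}=x').
\]
Recall that the norm of the exterior power $\wedge^nT$ is the product of the first $n$ singular values of $T$.

\begin{lemma}\label{Lem:wedge}
There is a constant $C$, depending only on $\mu$ and $p$, such that for all $n\ge1$,
\[
\big\|\wedge^n(T_2T_3\cdots T_{kt})\big\|\le\exp\big(-n(kt-1)+Ck^pE_p(\Phi)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{Eq:gap}, the sum $C_0:=\sum_{j\ge0}\|\mathsf P^j\|$ is finite, and we can fix $N$ with $\sum_{j\ge N}\|\mathsf P^j\|\le e^{-1}$. The entries of $T_i$ are non-negative and at most those of $\sum_j\mathsf P^j$, so $\|T_i\|\le C_0$. Let $I_i:=[(i-1)/k,i/k]$, and define the finite set
\[
Z_i:=\Big\{x\in\G:|\nabla\Phi|(x)>\frac1{k(N+1)},\quad\operatorname{dist}(\Phi(x),I_i)\le|\nabla\Phi|(x)\Big\}.
\]

We claim that a path which starts in $\Sigma_{i-1}$ and avoids $Z_i$ up to and including time $\tau_i<\infty$ has $\tau_i>N$. Extend the path backwards by one step to a point $w_{-1}\notin D_{i-1}$. Let $j\ge-1$ be the last time before $\tau_i$ at which it is outside $D_{i-1}$. Each of $w_{j+1},\dots,w_{\tau_i}$ satisfies the second condition in the definition of $Z_i$, and therefore fails the first. Thus
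\[
\frac1k<\Phi(w_{\tau_i})-\Phi(w_j)\le\frac{\tau_i-j}{k(N+1)},
\]
which proves the claim.

Write $T_i=T_i'+T_i''$, where $T_i'$ counts the paths that visit $Z_i$ by time $\tau_i$. The Markov property at the first such visit shows that $T_i'$ has rank at most $\#Z_i$. The claim shows that $\|T_i''\|\le e^{-1}$. So at most $\#Z_i$ singular values of $T_i$ exceed $e^{-1}$, and
\[
\|\wedge^nT_i\|\le e^{-n}(eC_0)^{\#Z_i}.
\]
A point $x$ lies in at most $2+2k|\nabla\Phi|(x)$ of the sets $Z_i$, and it lies in none unless $k|\nabla\Phi|(x)>1/(N+1)$. As $p\ge1$, this gives $\sum_i\#Z_i\le Ck^pE_p(\Phi)$. Multiplying the bounds for $2\le i\le kt$ finishes the proof.
\end{proof}

\begin{lemma}\label{Lem:l2}
Suppose that $h\ge l$. Let $U\subset\partial\G$ be compact, and let $Y\subset\G$ have closure in $\overline\G$ disjoint from $U$. Then $x\mapsto x\nu(U)$ and $x\mapsto x\check\nu(U)$ belong to $\ell^2(Y)$.
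\end{lemma}

\begin{proof}
The products $(x|\eta)$ are bounded for $x\in Y$ and $\eta\in U$. Theorem \ref{Thm:dim}, \eqref{Eq:PS} and Lemma \ref{Lem:shadow}(1) give $x\nu(U)\le Cm(x^{-1}U)\le Ce^{-\psi(x^{-1})}$. This is square summable because $\psi$ is critical. The proof for $\check\nu$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:rank}]
After composing $f$ with a Lipschitz function, we may assume that $0\le f\le1$, that $f=0$ near $\gamma^-$, and that $f=1$ near $\gamma^+$. Choose open neighborhoods $\Wc_\pm$ of $\gamma^\pm$ in $\overline\G$ such that $f=0$ on $\gamma^{-i}\Wc_-$ and $f=1$ on $\gamma^i\Wc_+$ for all $i\ge0$. Put
\[
\Phi_t:=\sum_{i=0}^{t-1}f\circ\gamma^{-i}.
\]
Then $\Phi_t=0$ on $\Wc_-$ and $\Phi_t=t$ on $\gamma^t\Wc_+$. The support of $|\nabla f|$ is relatively compact in $\overline\G\setminus\{\gamma^\pm\}$, where $\langle\gamma\rangle$ acts properly discontinuously. Its translates thus have bounded overlap, and $E_p(\Phi_t)\le Ct$.

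Fix $W$ and let $n=n(W)$. Write each $K_q$ with $q\le W$ as a sum of $\dim\Lc_q$ products of polynomials of weight $q$. This gives
\[
\sum_{q\le W}K_q(z,y)=\sum_{i=1}^nA_i(z)B_i(y),
\]
where $A_i$ and $B_i$ have weight $q_i\le W$, and each of the families $\{A_i\}$ and $\{B_i\}$ is linearly independent. Let $V\subset\Wc_-$ and $U\subset\Wc_+$ be compact neighborhoods of $\gamma^-$ and $\gamma^+$ in $\partial\G$. By Lemma \ref{Lem:unique}, the two families remain independent on $V$ and on $U$. Since $\check m$ and $m$ have full support, there are bounded Borel functions $\varphi_i$ supported in $V$ and $\varphi_j'$ supported in $U$ with
\[
\int\varphi_iA_j\,d\check m_0=\int\varphi_j'B_i\,dm_0=\delta_{ij}.
\]
We estimate from both sides the determinant of the $n\times n$ matrix
\[
M_t(i,j):=\int\varphi_i(\xi)\,\varphi_j'(\gamma^{-t}\eta)\,d\Jc(\xi,\eta).
\]

For the lower bound, Theorem \ref{Thm:dim} and \eqref{Eq:coord} give
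\begin{align*}
M_t(i,j)&=ce^{-t\psi(a)}\iint\varphi_i\,\varphi_j'\,K(z,\Ad_\gamma^ty)\,d\check m_0\,dm_0\\
&=ce^{-t\psi(a)}\Big(e^{-tq_i}\int\varphi_j'\,B_i(\Ad_b^ty)\,dm_0+O(e^{-tW'})\Big),
\end{align*}
where $W'>W$ is the least weight of a monomial that exceeds $W$. Divide the $i$-th row by $ce^{-t(\psi(a)+q_i)}$, and let $t\to\infty$ along a sequence on which $b^t$ tends to the identity. The resulting matrices tend to the identity matrix. So along this sequence
\begin{equation}\label{Eq:lower}
\liminf\frac1t\log|\det M_t|\ge-n(\psi(a)+W).
\end{equation}

For the upper bound, fix $k$ and use the sets $D_i$ and $\Sigma_i$ of $\Phi_t$. Every path from $V$ to $\gamma^tU$ has a first visit to $D_1$, and this visit is in $\Sigma_1$. By \eqref{Eq:cut},
\[
M_t(i,j)=\sum_{x\in\Sigma_1}\check u_i(x)u_j(x),\qquad\check u_i(x):=\int\varphi_i\,d\check\nu_x^{D_1},\quad u_j(x):=\int\varphi_j'\circ\gamma^{-t}\,d(x\nu).
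\]
A path converging to a point of $\gamma^tU$ enters all the sets $D_1,\dots,D_{kt}$. The strong Markov property therefore gives
\[
u_j|_{\Sigma_1}=T_2\cdots T_{kt}\,(u_j|_{\Sigma_{kt}}).
\]
We have $\check\nu_x^{D_1}\le x\check\nu$, $\Sigma_1\subset\G\setminus\Wc_-$ and $\gamma^{-t}\Sigma_{kt}\subset(\G\setminus\Wc_+)S$. By Lemma \ref{Lem:l2}, the norms of $\check u_i$ in $\ell^2(\Sigma_1)$ and of $u_j$ in $\ell^2(\Sigma_{kt})$ are bounded independently of $t$. Now $\det M_t$ is the matrix coefficient of $\wedge^n(T_2\cdots T_{kt})$ between $\check u_1\wedge\dots\wedge\check u_n$ and $u_1\wedge\dots\wedge u_n$. Lemma \ref{Lem:wedge} yields
\begin{equation}\label{Eq:upper}
\limsup_{t\to\infty}\frac1t\log|\det M_t|\le-nk+Ck^p,
\end{equation}
where $C$ depends on neither $k$ nor $W$.

From \eqref{Eq:lower} and \eqref{Eq:upper} we get $n\,(k-\psi(a)-W)\le Ck^p$. Taking $k=\lceil2(\psi(a)+W)\rceil$ gives $n\le2Ck^{p-1}$.
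\end{proof}

\section{Proofs of Theorems \ref{Thm:1} and \ref{Thm:2}}\label{Sec:proofs}

By Theorem \ref{Thm:dim}, in both cases it suffices to derive a contradiction from $h\ge l$.

\begin{proof}[Proof of Theorem \ref{Thm:1}]
Suppose that $h\ge l$, and let $H$ be quasiconvex of codimension one. There is an $H$-invariant partition $\G=Y_-\sqcup Y_+$ such that neither part lies in a bounded neighborhood of $H$, while all edges between the parts do. Let $\Lambda_H$ be the limit set of $H$, which may be empty.

Two elements of $\G$ close to a point of $\partial\G\setminus\Lambda_H$ are joined by a geodesic that stays far from $H$, so they lie in the same part. This divides $\partial\G\setminus\Lambda_H$ into two $H$-invariant open sets $\Omega_-$ and $\Omega_+$. Both are non-empty. Indeed, take points of $Y_\pm$ whose distances to $H$ tend to infinity, and translate them by $H$ so that $o$ is a nearest point of $H$. By quasiconvexity their Gromov products with elements of $H$ are bounded, so they accumulate in $\Omega_\pm$.

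Choose a loxodromic $\gamma\in\G$ with $\gamma^+\in\Omega_+$, and use the coordinates of Section \ref{Sec:kernel}. The function $z$ is bounded on $\Omega_-$, and the restriction $\omega$ of $\check m_0$ to $\Omega_-$ is a finite measure.

Let $D$ be a sufficiently large bounded neighborhood of $H$. Every path from $\Omega_-$ to $\Omega_+$ with steps in $S$ visits $D$, and does so finitely many times. Let $\Nc$ be the space of bounded $H$-invariant Borel functions $\varphi$ on $\Omega_-$ such that
\[
\int_{\Omega_-}\varphi\,d(x\check\nu)=0\quad\text{for all $x\in D$}.
\]
Since $H\backslash D$ is finite, $\Nc$ has finite codimension among the bounded $H$-invariant Borel functions.

Let $\varphi\in\Nc$. The second formula in \eqref{Eq:cut} is an equality on $\Omega_-\times\Omega_+$. Hence $\int_{\Omega_-\times U}\varphi(\xi)\,d\Jc(\xi,\eta)=0$ for every compact $U\subset\Omega_+$, the sums being absolutely convergent by Lemma \ref{Lem:Radon}. By Theorem \ref{Thm:dim} and \eqref{Eq:coord}, the analytic germ
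\[
y\mapsto\int\varphi(\xi)K(z(\xi),y)\,d\omega(\xi)
\]
vanishes at $y(\eta)$ for $m$-almost every $\eta$ near $\gamma^+$. By continuity it vanishes for every such $\eta$, and by Lemma \ref{Lem:unique} it is zero. Thus the signed measure $\varphi\omega$ annihilates $\Lc$.

Let $\pi$ be the form given by Lemma \ref{Lem:algebra}, viewed as a bounded function on $\Omega_-$. All moments of $\pi_*(\varphi\omega)$ vanish, so $\pi_*(\varphi\omega)=0$. For a Borel set $I\subset\R$, consider the measure
\[
\omega_I(A):=\omega(A\cap\pi^{-1}I)
\]
on the $\sigma$-field of $H$-invariant Borel subsets $A$ of $\Omega_-$. We have shown that every $\omega_I$ annihilates $\Nc$, so these measures span a finite dimensional space. Choose a basis from among them. Each basis element is at most $\omega$. The coordinates of $\omega_I$ in this basis are bounded by a constant times its total mass, since all norms on the space are equivalent. Therefore
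\begin{equation}\label{Eq:indep}
\omega(A\cap\pi^{-1}I)\le C\,\omega(A)\,\omega(\pi^{-1}I)
\end{equation}
for all Borel $I$ and all $H$-invariant Borel $A$.

We show that \eqref{Eq:indep} is impossible. By minimality of the action on $\partial\G$, some translate $x\check\nu$ charges $\Omega_-$. It is absolutely continuous with respect to $\check m$, and it gives no mass to the level sets of $\pi$, which lie in proper subvarieties. So $\pi_*\omega$ is not purely atomic. Hence there is a compact set $E\subset\Omega_-$ with $\omega(E)>0$ which meets every level set of $\pi$ in a null set. Put $c_0:=\omega(E)/\omega(\Omega_-)$. Repeated bisection of an interval containing $\pi(\Omega_-)$ gives nested intervals $I_j$, with lengths tending to $0$, such that the sets $E_j:=E\cap\pi^{-1}I_j$ satisfy
\[
\omega(E_j)\ge c_0\,\omega(\pi^{-1}I_j)>0.
\]
Taking $A=HE_j$ and $I=I_j$ in \eqref{Eq:indep}, we find that $\omega(HE_j)\ge c_0/C$ for all $j$.

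On the other hand, $H$ acts properly discontinuously on $\partial\G\setminus\Lambda_H$. So the translates of $E$ have bounded overlap, and $\sum_{x\in H}\omega(xE)<\infty$. The sets $E_j$ decrease to a null set, and $H$ preserves null sets. Dominated convergence gives
\[
\omega(HE_j)\le\sum_{x\in H}\omega(xE_j)\to0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:2}]
Choose an Ahlfors $Q$-regular metric in the conformal gauge of $\partial\G$ and a number $p\ge1$ such that $Q<p<h^\vee(G)$. Following Bourdon and Pajot \cite{BP}, take a non-constant Lipschitz function $f$ on $\partial\G$. Extend it continuously to $\overline\G$ by $f(x):=f(\eta_x)$, where $\eta_x$ is any point of $\Oc(x,R_0)$. For a fixed large $R$ we have $|\nabla f|(x)\le C\diam\Oc(x,R)$. The shadows with $|x|=j$ are comparable to balls, have bounded overlap, and have diameters at most $Ce^{-cj}$. Ahlfors regularity gives $\sum_{|x|=j}(\diam\Oc(x,R))^Q\le C$, and hence $E_p(f)<\infty$.

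Choose a loxodromic $\gamma\in\G$ with $f(\gamma^-)\ne f(\gamma^+)$. If $h\ge l$, then Lemma \ref{Lem:GK} and Proposition \ref{Prop:rank} give
\[
cW^{h^\vee(G)-1}\le n(W)\le CW^{p-1}
\]
for all large $W$. This contradicts the choice of $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
(1) Boundaries of free groups and of surface groups have conformal dimension at most $1$. By \cite{CT}, a torsion-free Anosov subgroup of $\SL(3,\R)$ is a free group or a surface group. By the same paper, a torsion-free projective Anosov subgroup of $\SL(4,\R)$ is isomorphic to a convex cocompact group of isometries of $\mathbb H^3$, so its boundary has conformal dimension at most $2$. Passing to a torsion-free subgroup of finite index does not change the boundary. Theorem \ref{Thm:2} therefore applies in all cases.

(2) A Hitchin group is Anosov for the set of all simple roots, and its limit set in $\mathbb P(\R^d)$ is a $C^1$ curve \cite{Labourie}. Every simple root $\alpha_i$ is critical \cite{PS}. So (1) gives $h<\lambda_i-\lambda_{i+1}$.

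For unit vectors $v$ and $v'$, the sine of the angle between $xv$ and $xv'$ is at most $\|\wedge^2x\|/(\|xv\|\|xv'\|)$. By \eqref{Eq:norm}, the image of $\Oc(x,R)$ in $\mathbb P(\R^d)$ thus has diameter at most $Ce^{CR-\alpha_1(\kappa(x))}$. Use the cover \eqref{Eq:cover} with $\psi=\alpha_1$ and let $\varepsilon\to0$. It shows that the stationary measure has Hausdorff dimension at most $h/(\lambda_1-\lambda_2)<1$.
\end{proof}

\begin{thebibliography}{GGKW17}

\bibitem[B\'en26]{Benard}
T.~B\'enard. Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$. arXiv:2609.17506, 2026.

\bibitem[Ben97]{Benoist}
Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires. \emph{Geom. Funct. Anal.}, 7:1--47, 1997.

\bibitem[BHM11]{BHM}
S.~Blach\`ere, P.~Ha\"issinsky and P.~Mathieu. Harmonic measures versus quasiconformal measures for hyperbolic groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 44:683--721, 2011.

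\bibitem[Bog26]{Bogachev}
N.~Bogachev. Singularity of harmonic measures for hyperbolic lattices. arXiv:2609.40357, 2026.

\bibitem[BP03]{BP}
M.~Bourdon and H.~Pajot. Cohomologie $\ell_p$ et espaces de Besov. \emph{J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem[BPS19]{BPS}
J.~Bochi, R.~Potrie and A.~Sambarino. Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.}, 21:3343--3414, 2019.

\bibitem[BQ16a]{BQ1}
Y.~Benoist and J.-F.~Quint. Central limit theorem on hyperbolic groups. \emph{Izv. Math.}, 80:3--23, 2016.

\bibitem[BQ16b]{BQ2}
Y.~Benoist and J.-F.~Quint. \emph{Random walks on reductive groups}. Springer, 2016.

\bibitem[BW12]{BW}
N.~Bergeron and D.~T.~Wise. A boundary criterion for cubulation. \emph{Amer. J. Math.}, 134:843--859, 2012.

\bibitem[CM98]{CM}
T.~H.~Colding and W.~P.~Minicozzi II. Weyl type bounds for harmonic functions. \emph{Invent. Math.}, 131:257--298, 1998.

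\bibitem[CT20]{CT}
R.~Canary and K.~Tsouvkas. Topological restrictions on Anosov representations. \emph{J. Topol.}, 13:1497--1520, 2020.

\bibitem[CZZ24]{CZZ}
R.~Canary, T.~Zhang and A.~Zimmer. Patterson--Sullivan measures for transverse subgroups. \emph{J. Mod. Dyn.}, 20:319--377, 2024.

\bibitem[DG73]{DG}
Y.~Derriennic and Y.~Guivarc'h. Th\'eor\`eme de renouvellement pour les groupes non moyennables. \emph{C. R. Acad. Sci. Paris S\'er. A}, 277:613--615, 1973.

\bibitem[GGKW17]{GGKW}
F.~Gu\'eritaud, O.~Guichard, F.~Kassel and A.~Wienhard. Anosov representations and proper actions. \emph{Geom. Topol.}, 21:485--584, 2017.

\bibitem[GMM18]{GMM}
S.~Gou\"ezel, F.~Math\'eus and F.~Maucourant. Entropy and drift in word hyperbolic groups. \emph{Invent. Math.}, 211:1201--1255, 2018.

\bibitem[Gou14]{Gouezel}
S.~Gou\"ezel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.}, 27:893--928, 2014.

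\bibitem[Hum08]{Humphreys}
J.~E.~Humphreys. \emph{Representations of semisimple Lie algebras in the BGG category $\mathcal O$}. American Mathematical Society, 2008.

\bibitem[Jan83]{Jantzen}
J.~C.~Jantzen. \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}. Springer, 1983.

\bibitem[Kai94]{Kai94}
V.~A.~Kaimanovich. Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces. \emph{J. Reine Angew. Math.}, 455:57--103, 1994.

\bibitem[Kai00]{Kai00}
V.~A.~Kaimanovich. The Poisson formula for groups with hyperbolic properties. \emph{Ann. of Math. (2)}, 152:659--692, 2000.

\bibitem[KLP11]{KLP}
V.~A.~Kaimanovich and V.~Le~Prince. Matrix random products with singular harmonic measure. \emph{Geom. Dedicata}, 150:257--279, 2011.

\bibitem[KT26]{KT}
P.~Kosenko and G.~Tiozzo. Singularity of harmonic measure for finitely supported random walks. arXiv:2609.19115, 2026.

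\bibitem[KV83]{KV}
V.~A.~Kaimanovich and A.~M.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem[KZ25]{KZ}
D.~M.~Kim and A.~Zimmer. Rigidity for Patterson--Sullivan systems with applications to random walks and entropy rigidity. Preprint, 2025.

\bibitem[Lab06]{Labourie}
F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.}, 165:51--114, 2006.

\bibitem[LP07]{LePrince}
V.~Le~Prince. Dimensional properties of the harmonic measure for a random walk on a hyperbolic group. \emph{Trans. Amer. Math. Soc.}, 359:2881--2898, 2007.

\bibitem[PS17]{PS}
R.~Potrie and A.~Sambarino. Eigenvalues and entropy of a Hitchin representation. \emph{Invent. Math.}, 209:885--925, 2017.

\bibitem[Qui02]{Quint}
J.-F.~Quint. Mesures de Patterson--Sullivan en rang sup\'erieur. \emph{Geom. Funct. Anal.}, 12:776--809, 2002.

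\bibitem[Sag95]{Sageev}
M.~Sageev. Ends of group pairs and non-positively curved cube complexes. \emph{Proc. London Math. Soc. (3)}, 71:585--617, 1995.

\bibitem[Sam24]{Sambarino}
A.~Sambarino. A report on an ergodic dichotomy. \emph{Ergodic Theory Dynam. Systems}, 44:236--289, 2024.

\bibitem[Tan22]{Tanaka}
R.~Tanaka. Non-noise sensitivity for word hyperbolic groups. arXiv preprint, November 2022.

\bibitem[Wan99]{Wang}
W.~Wang. Dimension of a minimal nilpotent orbit. \emph{Proc. Amer. Math. Soc.}, 127:935--936, 1999.

\end{thebibliography}

\end{document}
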